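# Near-optimal treewidth lower bounds for linear and semidefinite formulations, and lifting with a constant-size gadget

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every graph $G$ of treewidth $k$, every linear or semidefinite extended formulation of the boolean quadric polytope of $G$ has size $2^{k/\operatorname{polylog}k}$. The same holds for every multi-separator polytope on $G$ whose interactions include the edges. This proves a conjecture of Aboulker, Fiorini, Huynh, Macchia and Seif up to a polylogarithmic factor in the exponent, even for semidefinite programs. We also give explicit 0/1 polytopes whose semidefinite extension complexity is exponential in their dimension, optimal $2^{\Omega(n)}$ bounds for semidefinite relaxations of constraint satisfaction problems, and a lifting theorem for nonnegative rank with one fixed gadget.

## 1. Introduction

The boolean quadric polytope of a graph $G=(V,E)$ is
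$$\mathrm{BQP}(G)=\operatorname{conv}\{((x_v)_{v\in V},(x_ux_v)_{uv\in E}):x\in\{0,1\}^V\}.$$
Andres et al. [ADINZ] study the facets of the multi-separator polytope $\Xi_{GF}$ and describe it completely for paths with all pairs as interactions. This polytope is isomorphic to $\mathrm{BQP}(G)$ if $F=E$, and projects onto it if $F\supseteq E$. We address the question behind such work: which graphs admit a small exact description of any kind, allowing extra variables and semidefinite constraints?

Let $\mathrm{xc}(P)$ be the least number of facets of a polytope that projects onto $P$. Let $\mathrm{sxc}(P)\le\mathrm{xc}(P)$ be the least $r$ such that $P$ is an affine image of an affine slice of the cone $\mathbb S^r_+$ of positive semidefinite (psd) matrices.

### Previous results

* **General graphs.** For $n$-vertex graphs, $\mathrm{xc}(\mathrm{BQP}(G))\le2^{O(\mathrm{tw}(G)+\log n)}$. Aboulker et al. [AFHMS] conjectured that this is always tight and proved it for proper minor-closed classes. In general they obtained $2^{\Omega(h)}$, where $h$ is the side of the largest grid minor. This gives the exponent $\mathrm{tw}^{1/9-o(1)}$ by [CT], and a recent preprint [H] improves $1/9$ to $1/6$. Grid minors cannot give more than $1/2$.
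* **Explicit polytopes.** The best lower bound on xc for an explicit 0/1 polytope in dimension $n$ was $2^{\Omega(n/\log n)}$ [GJW]. Reaching $2^{\Omega(n)}$ is posed as a problem in [W, Problem 7] and [AFHMS].
* **Semidefinite programs.** Lee, Raghavendra and Steurer [LRS] proved $\mathrm{sxc}(\mathrm{BQP}(K_n))\ge2^{n^{\Omega(1)}}$. The preprint [O] proves $2^{\Omega(n)}$ for the perfect matching polytope, which has dimension $\Theta(n^2)$. Kothari and Lin [KL] prove $2^{\Omega(n/\log^2n)}$ for approximating constraint satisfaction problems.
* **Lifting.** The general lifting theorems for nonnegative rank [GLMWZ, KMR] need gadgets with $\Omega(\log n)$ input bits. Whether a constant number suffices was left open.

### New results

Say that $G$ *simulates* $H$ if $\mathrm{BQP}(H)$ is an affine image of a face of $\mathrm{BQP}(G)$.

**Theorem 1.** There is a constant $C$ such that every graph $G$ of sufficiently large treewidth $k$ simulates every graph with at most $k/\log^Ck$ vertices and edges. Moreover, for every $F\supseteq E$,
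$$\mathrm{sxc}(\Xi_{GF})\ \ge\ \mathrm{sxc}(\mathrm{BQP}(G))\ \ge\ 2^{k/\log^Ck}.$$

Since $\mathrm{sxc}(P)^2\ge\dim P$, the logarithms of both extension complexities of $\mathrm{BQP}(G)$ equal $k+\log n$ up to a factor $\operatorname{polylog}k$.

**Theorem 2.**

(a) There are explicit $n$-vertex graphs of maximum degree 3 with $\mathrm{sxc}(\mathrm{BQP}(G))=2^{\Theta(n)}$. In particular, $\mathrm{sxc}(\mathrm{BQP}(K_n))=2^{\Theta(n)}$. The same bound holds for the stable set polytopes of explicit bounded-degree graphs.

(b) Let $P$ be a Boolean predicate whose satisfying assignments have density $\rho_P$ and support a pairwise uniform distribution. Let $\rho_P<s<c<1$. Suppose a semidefinite relaxation of Max-$P$ on $n$ variables, in the sense of [LRS, KL], has value at most $c$ on all instances of optimum at most $s$. Then it has size $2^{\Omega(n)}$.

Both lifting arguments use the pattern-matrix gadget [S]:
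$$X=\{\pm1\}^m,\qquad Y=[m]\times\{\pm1\},\qquad g(x,(j,\sigma))=\sigma x_j.$$
For $f:\{\pm1\}^n\to\mathbb R$, put $M_f(x,y)=f(g^n(x,y))$, where $g^n$ acts coordinatewise. For a partial assignment $\rho\in\{+1,-1,*\}^n$, let $|\rho|$ be the number of fixed coordinates and $1_\rho$ the indicator of its subcube. Expectations and $L^2$ norms refer to uniform measures.

**Theorem 3.** Let $m=130$. For every $n$ and all nonnegative functions $a$ on $X^n$ and $b$ on $Y^n$, there are $w_\rho\ge0$ with
$$\mathbb E[a(x)b(y)\mid g^n(x,y)=z]=\sum_\rho w_\rho1_\rho(z),\qquad \sum_\rho2^{|\rho|}w_\rho\le\|a\|_2\|b\|_2 .$$
Consequently, let $0\le f\le1$, and let $M_f$ be entrywise within $\varepsilon\le1$ of a matrix of nonnegative rank $r$. Then for every $\delta>0$, $f$ is pointwise within $\varepsilon+\delta$ of a nonnegative combination of functions $1_\rho$ with $|\rho|\le\log_2(2r/\delta)$.

We do not remove the polylogarithmic factor from Theorem 1 in general. Theorem 3 removes it after a bounded blow-up. Let $G^{(c)}$ arise from $G$ by replacing vertices with $c$-cliques and edges with complete bipartite graphs.

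**Theorem 4.** For every $\Delta$ there is $c$ such that $\mathrm{xc}(\mathrm{BQP}(G^{(c)}))=2^{\Theta(\mathrm{tw}(G)+\log n)}$ for all graphs $G$ with $n\ge2$ vertices and maximum degree at most $\Delta$.

## 2. Preliminaries

Neither xc nor sxc increases on passing to a face or an affine image. We use two further standard facts.

**(F1)** [Y, FMPTW, GPT] If $p_x\in P$ and the affine functions $\ell_y$ are nonnegative on $P$, then the matrix $(\ell_y(p_x))$ has nonnegative rank at most $\mathrm{xc}(P)+1$ and psd rank at most $\mathrm{sxc}(P)+1$.

**(F2)** [BDP; FGPRT, Corollary 6.8] A matrix $M$ of psd rank $r$ can be written as $M(x,y)=\operatorname{tr}A(x)B(y)$, with $A(x),B(y)\in\mathbb S_+^r$ and $\max\|A(x)\|_{\rm op}\max\|B(y)\|_{\rm op}\le r\|M\|_\infty$.

**Penalties.** A *penalty* on $G$ is a linear combination of $1$, the $x_v$, and the $x_ux_v$ with $uv\in E$, that is nonnegative on $\{0,1\}^V$. Its zeros are the vertices of a face of $\mathrm{BQP}(G)$. The penalties $(x_u-x_v)^2$ show that a graph simulates its minors. Simulation is transitive.

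**Pseudo-expectations.** Write $z^S=\prod_{i\in S}z_i$. A *pseudo-expectation of order $d$* is a linear functional $\tilde{\mathbb E}$ on functions on $\{\pm1\}^n$ with $\tilde{\mathbb E}1=1$, with $|\tilde{\mathbb E}z^S|\le1$ for all $S$, and with $\tilde{\mathbb E}q^2\ge0$ whenever $\deg q\le d$.

**Large sides of cuts.** A connected graph of treewidth $k$ has a family of pairwise touching connected sets that no $k$ vertices hit [ST]. Let $F$ be a set of at most $k/2$ edges. The members of the family that avoid all ends of $F$ lie in one component $C(F)$ of $G-F$. If $F\subseteq F'$, then $C(F')\subseteq C(F)$.

Write $\delta(S)$ for the set of edges leaving $S$. When $|\delta(S)|\le k/2$, call $S$ *large* if it contains $C(\delta(S))$, and *small* otherwise. The same test can be made with $C(F)$ for any $F\supseteq\delta(S)$ of size at most $k/2$.

**One gadget.** Matrix norms are Frobenius norms unless marked otherwise. For a scalar or matrix function $a$ on $X$, put $p=\mathbb Ea$ and $u_j=\mathbb E[a(x)x_j]$. Then
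$$\mathbb E[a\mid x_j=\pm1]=p\pm u_j,\qquad \|p\|^2+\sum_{j=1}^m\|u_j\|^2\le\mathbb E\|a\|^2, \tag{1}$$
where the inequality is Bessel's.

## 3. Lifting to psd rank

We follow the framework of [LRS, KL], but take matrix square roots one coordinate at a time. Put $t=m^{1/4}$.

**Lemma 5.** Let $A:X^n\to\mathbb S^r_+$. For each $J\in[m]^n$ there is a psd matrix $\Gamma_J$, with $r\times r$ blocks $\Gamma_J^{S,T}$ indexed by $S,T\subseteq[n]$, such that for all $\xi\in\{\pm1\}^n$
$$\mathbb E[A(x)\mid x_{i,J_i}=\xi_i\ \forall i]=\sum_{S,T}t^{-|S|-|T|}\xi^S\xi^T\,\Gamma_J^{S,T},$$
and $\mathbb E_J\|\Gamma_J\|^2\le\mathbb E\|A\|^2$.

*Proof.* First let $n=1$. Fix $j$ and write $u=u_j$. By (1), $p\pm u$ are psd. Define symmetric matrices $U,W$ by $U\pm W=\sqrt{p\pm u}$. Then $p=U^2+W^2$ and $u=UW+WU$. Put
$$\Gamma_j=\begin{pmatrix}U\\ tW\end{pmatrix}\begin{pmatrix}U& tW\end{pmatrix}.$$
The required identity reads $p+\xi u=(U+\xi W)^2$, which holds.

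Since $U$ and $WUW$ are psd,
$$\|u\|^2=2\operatorname{tr}U^2W^2+2\operatorname{tr}UWUW\ge2\operatorname{tr}U^2W^2.$$
Since $U\pm W$ are psd, in an eigenbasis of $W$ we have $(U^2)_{ii}\ge U_{ii}^2\ge W_{ii}^2$. Hence $\operatorname{tr}W^4\le\operatorname{tr}U^2W^2\le\|u\|^2/2$. Using $2t^2-3\le t^4$,
$$\|\Gamma_j\|^2=\|p\|^2+2(t^2-1)\operatorname{tr}U^2W^2+(t^4-1)\operatorname{tr}W^4\le\|p\|^2+m\|u_j\|^2.$$
Average over $j$ and apply (1).

For $n>1$, apply this construction to $A(x',\cdot)$ for each $x'\in X^{n-1}$. This gives functions $\Gamma_j:X^{n-1}\to\mathbb S_+^{2r}$. Apply the induction hypothesis to each of them. The identities compose because they are linear, and the norm bounds compose as well. ∎

**Proposition 6.** Let $f\ge0$ on $\{\pm1\}^n$, and let $\tilde{\mathbb E}f\le-\varepsilon<0$ for a pseudo-expectation of order $d$. If $\eta=2en/(d\sqrt m)\le1/2$, then
$$\operatorname{rank}_{\rm psd}M_f\ge(\varepsilon/\|f\|_\infty)^{1/2}\,\eta^{-d/4}.$$

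*Proof.* Take a factorization of size $r$ as in (F2) and apply Lemma 5 to $A$. Given $g^n(x,y)=z$, the input $y=(J,\sigma)$ is uniform, and $x$ is uniform subject to $x_{i,J_i}=\sigma_iz_i$. Therefore
$$f(z)=\sum_{S,T}t^{-|S|-|T|}z^Sz^TQ_{S,T},\qquad Q_{S,T}=\mathbb E_{J,\sigma}\,\sigma^S\sigma^T\operatorname{tr}\big(B(J,\sigma)\Gamma_J^{S,T}\big).$$
The matrix $Q$ is psd because $B$ and $\Gamma_J$ are. By Cauchy–Schwarz,
$$\|Q\|\le(\mathbb E\|B\|^2)^{1/2}(\mathbb E\|\Gamma_J\|^2)^{1/2}\le r^2\|f\|_\infty.$$

The terms with $|S|,|T|\le d$ form a sum of squares of polynomials of degree at most $d$, so their pseudo-expectation is nonnegative. Cauchy–Schwarz on the remaining terms gives
$$\varepsilon\le\|Q\|\Big(\sum_{i>d}\binom{2n}{i}m^{-i/2}\Big)^{1/2}\le\|Q\|\Big(\sum_{i>d}\eta^i\Big)^{1/2}\le r^2\|f\|_\infty\,\eta^{d/2}.\qquad∎$$

## 4. Proof of Theorem 3

First let $n=1$. Define $p,u_j$ from $a$ as in (1), and write $b(j,\sigma)=q_j+\sigma v_j$. Nonnegativity gives $|u_j|\le p$ and $|v_j|\le q_j$. Also,
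$$\mathbb E[ab\mid g=z]=\mathbb E_j[pq_j+zu_jv_j].$$
Drop the index $j$, and let $u^\pm,v^\pm\ge0$ denote positive and negative parts. The key identity is
$$pq+zuv=\tfrac23\,(p-|u|)\big(q+\tfrac{|v|}2\big)+\tfrac13\,(p+2|u|)(q-|v|)+\sum_{\alpha,\beta\in\{\pm\}}2\,(4u^\alpha)\big(\tfrac{v^\beta}4\big)\,1[z=\alpha\beta].\tag2$$
Indeed, the first two terms sum to $pq-|uv|$, and the other four sum to $|uv|+zuv$.

Averaging (2) over $j$ gives
$$\mathbb E[ab\mid g=z]=\sum_{i=1}^{6m}\pi_i\,\varphi_i(a)\,\psi_i(b)\,1_{\rho_i}(z).$$
Here $\varphi_i(a),\psi_i(b)\ge0$ are the two bracketed factors of a term. The weights $\pi_i\in\{\frac2{3m},\frac1{3m},\frac2m\}$ and the labels $\rho_i\in\{+1,-1,*\}$ do not depend on $a$ or $b$. Expanding the squares and using (1) with $m=130$,
$$\begin{aligned}
\sum_i2^{|\rho_i|}\pi_i\varphi_i(a)^2&=\mathbb E_j[p^2+2u_j^2+128u_j^2]\le\mathbb Ea^2,\\
\sum_i2^{|\rho_i|}\pi_i\psi_i(b)^2&=\mathbb E_j[q_j^2+\tfrac12v_j^2+\tfrac12v_j^2]=\mathbb Eb^2.
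\end{aligned}\tag3$$

Now induct on $n$, the case $n=0$ being trivial. Put $a_i(x')=\varphi_i(a(x',\cdot))$ and $b_i(y')=\psi_i(b(y',\cdot))$. The coordinates are independent given $z$, so
$$\mathbb E[ab\mid g^n=z]=\sum_i\pi_i1_{\rho_i}(z_n)\,\mathbb E[a_ib_i\mid g^{n-1}=z'].$$
Expand each summand by the induction hypothesis. By Cauchy–Schwarz and (3), the resulting coefficients satisfy
$$\sum_\rho2^{|\rho|}w_\rho\le\sum_i2^{|\rho_i|}\pi_i\|a_i\|_2\|b_i\|_2\le\|a\|_2\|b\|_2.$$

Finally, let $M$ be a sum of $r$ nonnegative rank-one matrices $a(x)b(y)$. Each has $\|a\|_2\|b\|_2\le\|M\|_\infty$, so
$$\mathbb E[M\mid g^n=z]=\sum_\rho w_\rho1_\rho(z),\qquad w_\rho\ge0,\qquad\sum_\rho2^{|\rho|}w_\rho\le r\|M\|_\infty.\tag4$$
If $M$ is within $\varepsilon$ of $M_f$, the left side is within $\varepsilon$ of $f$, and $\|M\|_\infty\le2$. Dropping the terms with $2^{|\rho|}>2r/\delta$ changes the sum by at most $\delta$. ∎

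## 5. Proofs of Theorems 2 and 4

We use Tseitin's parity contradiction and a version of Grigoriev's functional [G]. Let $G$ be connected, with $n$ vertices, maximum degree at most $\Delta$, and treewidth $k\ge\max(6,2\Delta)$. Fix signs $b_v$ with product $-1$. For $z\in\{\pm1\}^E$ put
$$f(z)=\sum_{v\in V}\frac{1-b_vz^{\delta(v)}}2-1.$$
Since $\prod_vb_vz^{\delta(v)}=-1$, we have $0\le f\le n$.

**The functional.** Define $\tilde{\mathbb E}z^{\delta(S)}=\prod_{v\in S}b_v$ for small $S$, and let $\tilde{\mathbb E}$ vanish on all other monomials. Singletons are small, so $\tilde{\mathbb E}f=-1$.

This functional has order $d=\lfloor k/6\rfloor$. To see this, call edge sets of size at most $d$ equivalent if their symmetric difference is a cut. The matrix $(\tilde{\mathbb E}z^{F\triangle F'})$ is block diagonal with respect to the equivalence classes.

Let $F,F',F_0$ lie in one class. The small sides of $F\triangle F_0$ and $F'\triangle F_0$ both avoid $C(F\cup F'\cup F_0)$, so their symmetric difference is small. Thus
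$$\tilde{\mathbb E}z^{F\triangle F'}=\tilde{\mathbb E}z^{F\triangle F_0}\cdot\tilde{\mathbb E}z^{F'\triangle F_0},$$
and each block is psd.

**The face.** Let $c=2^{m\Delta}$. In the clique of $G^{(c)}$ replacing $v$, choose one variable $\omega_{v,s}$ for each $s\in X^{\delta(v)}$, and force the others to zero. Impose the penalties $(\sum_s\omega_{v,s}-1)^2$. Also impose $\omega_{u,s}\omega_{v,s'}$ whenever $s$ and $s'$ disagree on the edge $uv$.

The vertices of the resulting face correspond to the points $x\in X^E$. For fixed $y$, the term of $M_f(x,y)$ belonging to $v$ depends only on $x|_{\delta(v)}$. So $M_f(\cdot,y)$ is a nonnegative affine function of $\omega$ on this face. By (F1),
$$\mathrm{xc}(\mathrm{BQP}(G^{(c)}))+1\ge\operatorname{rank}_+M_f,\qquad\mathrm{sxc}(\mathrm{BQP}(G^{(c)}))+1\ge\operatorname{rank}_{\rm psd}M_f.\tag5$$

**Proof of Theorem 4.** The upper bound follows from [AFHMS], since $\mathrm{tw}(G^{(c)})<c(k+1)$. By dimension, $\mathrm{xc}\ge n$, which settles the lower bound for bounded $k$.

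Otherwise, pass to a component of treewidth $k$, take $m=130$, and apply $\tilde{\mathbb E}$ to (4) with $M=M_f$. We have $\tilde{\mathbb E}1_\rho=\tilde{\mathbb E}1_\rho^2\ge0$ for $|\rho|\le d$, and $|\tilde{\mathbb E}1_\rho|\le1$ always. Hence
$$1\le\sum_{|\rho|>d}w_\rho\le2^{-k/6}\,n\operatorname{rank}_+M_f.$$
Combine this with (5) and $\mathrm{xc}\ge n$. ∎

**Proof of Theorem 2.** (a) Let $G$ be an explicit bounded-degree expander, so that $d=\Omega(|E|)$. A constant $m$ makes $\eta\le1/2$. Proposition 6 and (5) then give $\mathrm{sxc}(\mathrm{BQP}(G^{(c)}))\ge2^{\Omega(n)}$.

The graph $G^{(c)}$ has $O(n)$ edges. Splitting its vertices shows that it is a minor of a graph of maximum degree 3 on $O(n)$ vertices. Padding with isolated vertices gives all large orders.

For stable sets, join two variables $\omega_{v,s}$ if they belong to the same vertex or disagree on an edge. Making the clique inequalities $\sum_s\omega_{v,s}\le1$ tight gives a face with the same vectors $\omega$ as vertices, so the same argument applies. The upper bounds follow by counting vertices.

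(b) By [BCK] (see [KL, Fact 2.2]), for all large $\nu$ there is an instance $\mathcal I$ on $\nu$ variables with optimum at most $s$ and sum-of-squares value 1 in degree $2d=\Omega(\nu)$. Set the moments of degree above $2d$ to zero. The other moments have absolute value at most 1 by Cauchy–Schwarz.

Proposition 6 therefore applies to $f=c-\mathcal I$, with $\varepsilon=1-c$ and constant $m$. Each column of $M_f$ has the form $c-\mathcal I_y$, where $\mathcal I_y$ is an instance on $m\nu$ variables of optimum at most $s$. By [LRS, Proposition 6.1], the size of the relaxation is at least the psd rank of this matrix. Take $\nu=\lfloor n/m\rfloor$. ∎

## 6. Proof of Theorem 1

It suffices to prove the simulation statement. The lower bound then follows from Theorem 2(a), after increasing $C$.

We will embed an expander in $G$ using wires that may cross only where $G$ can implement a crossing. The main step is a dichotomy: each region of $G$ can either implement many crossings, or expands so well that wires can avoid each other.

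### 6.1 Tools

A *separation* $(A,B)$ is a pair of vertex sets that cover the graph, with no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$.

In a connected graph we may assume that the branch sets of a grid minor partition the vertices. A *row* is the union of the branch sets of a row of the grid. A separation *points to the grid* if $B\setminus A$ contains a row. If its order is less than the side of the grid, all rows avoiding $A\cap B$ lie on one side, because some column also avoids $A\cap B$.

We use four results from the literature.

**(A)** [CC15] A graph of treewidth $k$ has a minor with maximum degree 3, at most $k^4\operatorname{polylog}k$ vertices, and treewidth at least $k/\operatorname{polylog}k$.

**(B)** (The polynomial grid theorem [CC16], in the form for well-linked sets [TW].) There is an integer $c_0$ with the following property for $\gamma\ge3$. Let $W$ be a vertex set such that deleting any at most $\gamma^{c_0}$ vertices leaves a component containing more than $\frac23$ of $W$. Then there is a $\gamma\times\gamma$ grid minor such that every separation $(A,B)$ of order less than $\gamma$ pointing to it has $|W\cap B|>\frac23|W|$.

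**(C)** (The cut-matching game [KRV].) Let $N$ be even. In each round we name a bisection of $[N]$ and are given a perfect matching across it. We can ensure that after $O(\log^2N)$ rounds the union of the matchings has edge expansion $\Omega(1)$.

**(D)** [CN] An $N$-vertex graph with edge expansion at least $\beta\in(0,1)$ and maximum degree $D$ contains as a minor every graph with at most $(\beta/D)^{c_1}N/(c_1\log N)$ vertices and edges. Here $c_1$ is an absolute constant.

We also use an elementary *grouping fact*. Consider a connected graph of maximum degree 3, with integer vertex weights in $[0,3]$ and total weight at least $M\ge3$. It can be partitioned into connected sets of weight in $[M,4M]$. To do so, root a spanning tree at a leaf, repeatedly cut off a minimal rooted subtree of weight at least $M$, and add the remainder to the last piece.

### 6.2 Crossing wires in a grid

**Lemma 7.** For each $z$ there is $h=z^{O(1)}$, $h\ge z$, with the following property. Partition the first $y\le z$ vertices of the top row of the $h\times h$ grid into classes. Then some penalty has zeros that restrict, on these vertices, to exactly the assignments constant on each class.

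*Proof.* As in [AFHMS], we use a planar crossover. The penalty $(a+b+c-2w)^2$, with $w$ drawn inside the triangle $abc$, expresses that $a+b+c$ is even. Place $a,b,a',b'$ cyclically around a vertex $s$, and impose even parity on $abs$, $ba's$ and $b'as$. This planar gadget forces exactly $a'=a$ and $b'=b$.

Draw the required equalities as curves in a disc, with the $y$ vertices on its boundary. Replace each of the $O(z^2)$ crossings by the gadget. The resulting plane graph is a minor of a grid of polynomial size, with its boundary vertices in the prescribed positions. ∎

The next lemma and its method are due to Marx, Seymour and Wollan [MSW]. We include a proof to make the polynomial bound explicit.

**Lemma 8.** Let $h\ge z$ and $\gamma=(z+1)(h+2z+1)$. Let $(A,B)$ be a separation of order $y\le z$ of a connected graph, pointing to a $\gamma\times\gamma$ grid minor. Suppose that no separation $(A',B')$ with $A\subseteq A'$ that points to the grid has smaller order. Then the subgraph induced by $B$ has an $h\times h$ grid minor whose first $y$ top-row branch sets each contain one vertex of $A\cap B$.

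*Proof.* Consider edges with an end outside $A$. As long as the hypothesis is preserved, contract such edges inside branch sets, and delete such edges between branch sets if the grid minor does not need them.

Call a separation $(A',B')$ *tight* if it has order $y$, points to the grid, and has $A\subseteq A'$. Since order is submodular and $\gamma>2z$, some tight separation $(A^*,B^*)$ has $A'\subseteq A^*$ for every tight $(A',B')$.

If one of our operations on an edge $uv$ destroyed the hypothesis, undoing it would give a tight separation with $u,v\in A'$. Hence every vertex outside $A^*$ is now a whole branch set and is incident only with grid edges.

All but $z$ rows lie outside $A^*$, so some $h+2z$ consecutive rows do. In these rows choose an $h\times h$ subgrid $Q$ surrounded by $z$ concentric cycles. Let $Q_0$ be the first $y$ vertices of its top row.

Suppose a set $S$ of fewer than $y$ vertices meets every $A$–$Q_0$ path that avoids $Q\setminus Q_0$. Then $S$ misses one of the $y$ paths of length $z$ running up from $Q_0$, one of the $z$ cycles, and one of the $z$ rows above $Q$. Their union is connected, and the cycle separates $Q$ from $A$. So $S$ separates $A$ from that row in the whole graph, contrary to the hypothesis.

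Menger's theorem now gives $y$ disjoint $A$–$Q_0$ paths avoiding $Q\setminus Q_0$. They start in $A\cap B$ and lie in $B$. Add them to the branch sets of $Q_0$ and undo the contractions. ∎

### 6.3 A well-linked region

By (A), we may assume that $G$ is connected and has maximum degree 3, treewidth $k$, and $n\le k^5$ vertices. Throughout, $k$ is sufficiently large.

Put $\ell=\lceil\log_2k\rceil$. Let $r=O(\ell^2)$ bound the number of rounds in (C) for $N\le k$. Put $z=2r$, and take $h,\gamma$ from Lemmas 7 and 8. Set
$$\kappa=\ell^{12},\quad\alpha=\frac1{\kappa\ell},\quad s=\frac{4z}\alpha,\quad\theta=16\kappa s+\frac{30\gamma^{c_0}}\alpha,\quad T=6\kappa\theta,\quad w=\lfloor k/4\rfloor.$$
The numbers $\kappa,1/\alpha,s,\theta,T$ are all $\ell^{O(1)}$.

Choose a large set $R$ of minimum size such that $|\delta(R)|\le w$ and $V\setminus R$ is nonempty and connected. The complement of a vertex qualifies, so $R$ exists. We have $|\delta(R)|=w$, since otherwise we could remove from $R$ a vertex adjacent to $V\setminus R$.

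Call the edges of $\delta(R)$ *terminal edges*. Let $\tau(S)$ count those incident with $S\subseteq R$, and let $e(S,S')$ count the edges between two sets. For every partition $R=S\sqcup S'$,
$$e(S,S')\ge\min(\tau(S),\tau(S')).\tag6$$
Otherwise both sets have fewer than $w$ outgoing edges, and one of them, say $S$, is large. Take the component of $G-S$ containing $V\setminus R$. It meets $S'$, so its complement is a smaller choice of $R$, a contradiction. In particular, $R$ is connected.

### 6.4 A highly connected auxiliary graph

We begin with a clustering of the kind used in [C]. The *ports* of $S\subseteq R$ are the edges of $\delta(S)$, including terminal edges. Call $S$ a *cluster* if it has at most $T$ ports and every partition $S=S_1\sqcup S_2$ satisfies
$$e(S_1,S_2)\ge\alpha\min_i|\delta(S)\cap\delta(S_i)|.\tag7$$
Clusters are connected, and singletons are clusters. Partition $R$ into clusters so that the number of edges between different clusters is minimum.

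**Lemma 9.** If a union $U$ of clusters has at most $T$ ports, then at most $\theta/5$ edges join different clusters in $U$.

*Proof.* Starting from $U$, split sets that violate (7) until only clusters remain. Suppose a split divides $b=b_1+b_2$ ports, with $b_1\le b_2$, and cuts $e<\alpha b_1$ edges. The new sets have $b_1+e\le(1+\alpha)b/2$ and $b_2+e\le b$ ports. As $\alpha\le1/10$,
$$(b_1+e)^{1+6\alpha}+(b_2+e)^{1+6\alpha}\le b^{6\alpha}\big((1+\alpha)\,0.55^{6\alpha}\,b_1+\alpha b_1+b_2\big)\le b^{1+6\alpha}.$$
So the final clusters have at most $|\delta(U)|T^{6\alpha}$ ports in total. The number of edges cut is therefore at most
$$T(T^{6\alpha}-1)=O(\theta\log\ell/\ell)\le\theta/5.$$
The lemma follows from the minimality of our partition. ∎

Now repeatedly merge two adjacent members of the partition if both have fewer than $\theta$ ports. Call the resulting sets *parts*. A part is *heavy* if it has at least $\theta$ ports, and *light* otherwise. No two light parts are adjacent.

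A *hub* is an original cluster with at least $\theta$ ports. Hubs are never merged, and every other part has fewer than $2\theta$ ports. By the grouping fact, split each hub into connected *sectors*, each incident with between $s$ and $4s$ ports of the hub.

Define a graph $H$ whose *nodes* are the sectors and the non-hub parts. Two nodes are adjacent if an edge of $G$ joins them or if they are sectors of the same hub. All sectors count as heavy nodes.

The graph $H$ is connected, has at least $w/T$ nodes, and has maximum degree at most $2T$. Its light nodes are pairwise nonadjacent. In particular, it has more than $\kappa+1$ heavy nodes.

**Lemma 10.** For every set $J$ of at most $\kappa$ nodes, the heavy nodes of $H-J$ lie in one component.

*Proof.* Otherwise, split $H-J$ into two sides, each containing a heavy node, with no edges between them. Every hub has at least $\theta/(4s)>\kappa$ sectors, and those outside $J$ lie on one side. Assign the whole hub to that side.

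This partitions $R$ into $U_1,U_2,U_0$, where $U_0$ is the union of the non-hub parts in $J$. Both $U_1$ and $U_2$ contain a heavy part. We have $|\delta(U_0)|\le2\kappa\theta$. Every $U_1$–$U_2$ edge is a hub port at a sector in $J$, so $e(U_1,U_2)\le4s\kappa\le\theta/4$.

By (6), we may assume $\tau(U_1)\le3\kappa\theta$. Then $U=U_0\cup U_1$ has at most $6\kappa\theta=T$ ports.

Take a heavy part in $U_1$. By (6) and $T<w/2$, at least half of its ports are not terminal edges. At most $\theta/4$ of them go to $U_2$. So at least $\theta/4$ go to other parts in $U$, contradicting Lemma 9. ∎

### 6.5 Disjoint layers of wires

Let $M=\ell^{O(1)}$ be sufficiently large, as specified below. By the grouping fact, partition $V\setminus R$ into connected sets, each incident with between $M$ and $4M$ terminal edges. Ignore one set if their number is odd. Call the remaining sets $Z_1,\dots,Z_N$ *terminals*. Then $N\ge k/\ell^{O(1)}$.

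A *wire* is a path through $H$ that joins two terminals, beginning and ending with terminal edges. If the nodes are coloured, a wire has colour $c$ when all its nodes do.

**Lemma 11.** The nodes of $H$ can be coloured with $r$ colours so that the following holds. For every colour $c$ and every bisection of the terminals, there are $N/2$ wires of colour $c$ that match the two halves and together visit each part at most once.

Random layers were used for routing by Rao and Zhou [RZ]. Step 1 below follows Censor-Hillel, Ghaffari and Kuhn [CGK].

*Proof.* Give each node an independent uniform label $(c,i)\in[r]\times\{0,\dots,5\ell+1\}$, and let $c$ be its colour. Each label has probability $p=\Omega(\ell^{-3})$.

Fix $c$, and expose the nodes labelled $(c,0),(c,1),\dots$ in successive stages. Given the past, each node not yet exposed is exposed in the next stage independently, with probability at least $p$. We show that colour $c$ fails with probability $o(1/r)$.

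*Step 1: there is a connected set $K$ of colour $c$ within distance 2 of every node.*

By Lemma 10 and Menger's theorem, each heavy node $u$ has $\kappa$ paths to other heavy nodes that are disjoint except at $u$. Stop each at the first heavy node after $u$. It then has at most two edges.

Except with probability $ne^{-p^2\kappa}$, every $u$ has such a path whose nodes other than $u$ are exposed in stage 0. Let $K$ be the union of these exposed pieces. Every heavy node has a neighbour in $K$, and every component of $K$ contains a heavy node.

Suppose $K$ is disconnected, and let $Q$ be a component. Lemma 10 gives $\kappa$ paths from $Q$ to $K\setminus Q$ with disjoint interiors. Shorten each as far as possible, using only its own interior nodes. Only its first and last interior nodes then have neighbours in $K$. The others are light, so it has at most three interior nodes.

Except with probability $ne^{-p^3\kappa}$, every component has such a path fully exposed after the next stage. Adding these paths to $K$ at least halves the number of components. So $K$ is connected after stage $5\ell$. Since $p^3\kappa=\Omega(\ell^3)$, the total failure probability is $o(1/r)$. Every light node has a heavy neighbour, so every node is within distance 2 of $K$.

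*Step 2: no few parts separate many terminals.*

We show that, after the last stage, the following holds.

(∗) Let $f\ge0$, let $I,I'$ be disjoint sets of $f+1$ terminals each, and let $Y$ be the set of nodes of $f$ parts. Then some wire of colour $c$ joins $I$ to $I'$ and avoids $Y$.

Fix $f,I,I',Y$. Since $|Y|\le fT$, the graph $K-Y$ has at most $2T^2f+1$ components. Fix a marking of these components as *left* or *right*. Mark $I$ left and $I'$ right.

By (6) and the max-flow min-cut theorem, $G$ has $(f+1)M$ edge-disjoint paths from $I$ to $I'$ through $R$. They project to walks in $H$. Each node meets at most $T$ of the walks, because its part has at most $T$ ports. Hence at most $\Lambda=5T^3$ walks come within distance 2 of a given node. Discard the walks that come within distance 2 of $Y$. If $M\ge2T\Lambda$, at least $(f+1)M/2$ remain.

For each node on a remaining walk, fix a shortest path to $K$. It avoids $Y$. Give the node the mark of the component where this path ends.

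Along each walk, including its two terminals, the mark changes somewhere. The one or two shortest paths at that place form a *connector* from a left component or terminal to a right one. A connector has at most four nodes outside $K$, all within distance 2 of its walk. So we can greedily select $(f+1)M/(8\Lambda)$ connectors that are disjoint outside $K$. The probability that none has colour $c$ is at most
$$\exp\big(-p^4(f+1)M/(8\Lambda)\big).$$

For given $f$, there are at most $n^{3f+2}2^{2T^2f+1}$ choices of $I,I',Y$ and the marking. Hence, for a suitable $M=\ell^{O(1)}$, with probability $1-o(1/r)$ every choice has a connector of colour $c$.

If (∗) failed, we could mark as left exactly the components reachable from $I$ in colour $c$ while avoiding $Y$. This marking has no connector of colour $c$. So (∗) holds.

*Step 3: Menger's theorem.*

Take the nodes of colour $c$, identify those in the same hub, and add the terminals as vertices. Suppose fewer than $N/2$ vertices separate the two halves of a bisection, and $f$ of these vertices are not terminals. Then more than $f$ terminals remain in each half, contradicting (∗).

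So there are $N/2$ disjoint paths between the halves. Every terminal is an end of one of them, so they are the required wires. ∎

### 6.6 Implementing the wires

Play the game (C) on the terminals, answering round $c$ with wires of colour $c$ from Lemma 11. Let $\mathcal E$ be the simple graph underlying the union of the matchings. It has $N$ vertices, maximum degree at most $r$, and edge expansion $\Omega(1/r)$. By (D), it remains to prove that $G$ simulates $\mathcal E$.

Each non-hub part carries at most one wire. Each hub carries at most $r$ wires, and different wires use different sectors.

**Lemma 12.** Each hub has a penalty with the following property. Restricted to the vertices where wires enter and leave the hub, its zeros are exactly the assignments in which every wire has equal values at entry and exit.

*Proof.* Work in the subgraph induced by the hub. Let $W$ be the set of its vertices incident with ports, so $|W|\ge\theta/3$.

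The hypothesis of (B) holds. Otherwise, after deleting at most $\gamma^{c_0}$ vertices, some union of components would contain between $\frac13$ and $\frac23$ of $W$. This union would send at most $3\gamma^{c_0}<\alpha\theta/9$ edges to the rest of the hub, contradicting (7). Take the grid minor supplied by (B).

There are at most $z$ entry and exit vertices. Among the separations $(A,B)$ that point to the grid and have all these vertices in $A$, choose one of minimum order. Its order is at most $z$.

By (B), the set $B$ is incident with more than $2\theta/9>3z/\alpha$ ports. By (7), the set $A\setminus B$ is therefore incident with at most $3z/\alpha<s$ ports. So no sector lies inside $A\setminus B$. Sectors are connected, so every component of the intersection of a sector with $A$ meets $A\cap B$.

For each sector used by a wire, impose equality along its edges inside $A$. By Lemmas 8 and 7, impose on $B$ a penalty that equates the vertices of $A\cap B$ lying in sectors of the same wire, and puts no other restriction on $A\cap B$. Together these penalties force each entry to equal its exit.

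Conversely, choose any values for the wires. Give every vertex of $A$ in a used sector the value of its wire, and set the rest of $A$ to zero. This assignment extends over $B$ to a zero of the penalty. ∎

Orient each wire, and add up the following penalties:

* the hub penalties of Lemma 12;
* equality along all edges inside terminals and inside used non-hub parts;
* equality along the first terminal edge of each wire, and along each of its edges between parts.

In any zero of the sum, each terminal $Z_i$ has a constant value $\xi_i$, and every $\xi\in\{0,1\}^N$ occurs. A wire from $Z_i$ to $Z_j$ carries $\xi_i$ up to its last edge. The coordinate of that edge therefore equals $\xi_i\xi_j$.

So this face of $\mathrm{BQP}(G)$ projects onto $\mathrm{BQP}(\mathcal E)$. This proves Theorem 1. ∎

## References

* [ADINZ] B. Andres, S. Di Gregorio, J. Irmai, L. F. Naumann, S. Zhao. The canonical facets of multi-separator polytopes. arXiv:2608.16861.
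* [AFHMS] P. Aboulker, S. Fiorini, T. Huynh, M. Macchia, J. Seif. Extension complexity of the correlation polytope. arXiv:1806.00541.
* [BCK] B. Barak, S. O. Chan, P. Kothari. Sum of squares lower bounds from pairwise independence. STOC 2015.
* [BDP] J. Briët, D. Dadush, S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. Math. Program., 2015.
* [C] J. Chuzhoy. Routing in undirected graphs with constant congestion. STOC 2012.
* [CC15] C. Chekuri, J. Chuzhoy. Degree-3 treewidth sparsifiers. SODA 2015.
* [CC16] C. Chekuri, J. Chuzhoy. Polynomial bounds for the grid-minor theorem. J. ACM, 2016.
* [CGK] K. Censor-Hillel, M. Ghaffari, F. Kuhn. A new perspective on vertex connectivity. SODA 2014.
* [CN] J. Chuzhoy, R. Nimavat. Large minors in expanders. arXiv:1901.09349.
* [CT] J. Chuzhoy, Z. Tan. Towards tight(er) bounds for the excluded grid theorem. J. Combin. Theory B, 2021.
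* [FGPRT] H. Fawzi, J. Gouveia, P. Parrilo, R. Robinson, R. Thomas. Positive semidefinite rank. Math. Program., 2015.
* [FMPTW] S. Fiorini, S. Massar, S. Pokutta, H. R. Tiwary, R. de Wolf. Exponential lower bounds for polytopes in combinatorial optimization. J. ACM, 2015.
* [G] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. Theoret. Comput. Sci., 2001.
* [GJW] M. Göös, R. Jain, T. Watson. Extension complexity of independent set polytopes. SIAM J. Comput., 2018.
* [GLMWZ] M. Göös, S. Lovett, R. Meka, T. Watson, D. Zuckerman. Rectangles are nonnegative juntas. SIAM J. Comput., 2016.
* [GPT] J. Gouveia, P. Parrilo, R. Thomas. Lifts of convex sets and cone factorizations. Math. Oper. Res., 2013.
* [H] M. Hajiaghayi. A polynomial-time sixth-power excluded grid theorem. arXiv:2611.16755.
* [KL] P. Kothari, A. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.
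* [KMR] P. Kothari, R. Meka, P. Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. STOC 2017.
* [KRV] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. J. ACM, 2009.
* [LRS] J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.
* [MSW] D. Marx, P. Seymour, P. Wollan. Rooted grid minors. J. Combin. Theory B, 2017.
* [O] OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, github.com/openai/math, 2026.
* [RZ] S. Rao, S. Zhou. Edge disjoint paths in moderately connected graphs. SIAM J. Comput., 2010.
* [S] A. Sherstov. The pattern matrix method. SIAM J. Comput., 2011.
* [ST] P. Seymour, R. Thomas. Graph searching and a min-max theorem for tree-width. J. Combin. Theory B, 1993.
* [TW] D. Thilikos, S. Wiederrecht. Excluding surfaces as minors in graphs. arXiv:2306.01724.
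* [W] S. Weltge. Sizes of linear descriptions in combinatorial optimization. PhD thesis, Magdeburg, 2015.
* [Y] M. Yannakakis. Expressing combinatorial optimization problems by linear programs. J. Comput. System Sci., 1991.
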